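\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\F{\mathbb{F}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\im{\operatorname{Im}}
\newcommand\supp{\operatorname{supp}}
\newcommand\rad{\operatorname{rad}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\PP{\operatorname{P}}
\newcommand\Endo{\operatorname{End}}
\newcommand\id{\mathrm{id}}

\begin{document}

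\title[Stationary measures without moments]{Stationary probability measures on projective spaces without moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 37H15; Secondary 60J05, 60B15}
\keywords{Stationary measures, random matrix products, heavy tails, local fields}

\begin{abstract}
Aoun and Sert classified the stationary probability measures on a real projective space $\PP(V)$ for random matrix products with finite first moment. We remove the moment assumption and allow any local field. For every probability measure on $\GL(V)$, the ergodic stationary measures are parametrized by the minimal sets in finitely many canonical subquotients of $V$. Over the reals they are the unique lifts of homogeneous measures along an invariant filtration, and an orbit of the Zariski closure carries at most one of them. The semisimplicity theorem in the critical case also holds without moments. Lyapunov exponents are replaced by a partial order on the composition factors of $V$.
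\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a local field, $V$ a non-zero finite-dimensional $\F$-vector space, and $X_1,X_2,\ldots$ independent random elements of $\GL(V)$ with common law $\mu$. A probability measure $\nu$ on $\PP(V)$ is \emph{stationary} if $\mu\ast\nu=\nu$, and \emph{ergodic} if it is extremal among stationary probability measures. This paper describes these measures for an arbitrary $\mu$.

The subject goes back to Furstenberg \cite{F}. When $V$ is semisimple, Guivarc'h--Raugi \cite{GR2} and Benoist--Quint \cite{BQ} showed that the ergodic measures correspond to the minimal subsets of $\PP(V)$ and, over $\R$, to the compact orbits of the Zariski closure. That theory needs no moments.

Beyond the semisimple case, the general theory has relied on a \emph{finite first moment}, that is, on the integrability of $\log\max\{\|g\|,\|g^{-1}\|\}$. Under this assumption Furstenberg--Kifer \cite{FK} and Hennion \cite{He} filtered $V$ by exponential growth rates. Benoist--Bru\`ere \cite{BB} treated affine Grassmannians for compactly supported laws, and Aoun--Guivarc'h \cite{AG} treated a simple top exponent over any local field. Aoun--Sert \cite{AS1,AS2} then obtained the full classification over $\R$, with the first moment as the only hypothesis. Recent work on reducible products, such as the limit theorems of \cite{BM} and the study of infinite stationary measures in \cite{ABP}, assumes stronger moments.

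Results for heavy tails are available for affine recursions. Bougerol--Picard \cite[\S 2]{BP} showed that if an affinely irreducible recursion has a stationary law, then the products of its linear parts tend to zero almost surely. Goldie--Maller \cite{GM} settled the existence problem on the line, and Erhardsson \cite{Er} extended much of their work to higher dimensions.

Our aim is to free the classification of \cite{AS2} from its moment hypothesis and to extend it to all local fields. Two difficulties appear. Lyapunov exponents need not exist, and two blocks of the random product may overtake each other infinitely often. Moreover, the diagonal blocks no longer decide whether a stationary measure on a quotient lifts (Remark \ref{rk.examples}). We deal with both by comparing norms along sample paths, as follows.

\bigskip

Let $\Gamma_\mu$ be the closed semigroup generated by $\supp\mu$ and the identity, $H_\mu<\GL(V)$ its Zariski closure, and $H_\mu^o$ the Zariski identity component. Let $R_n$ be the position of the walk $X_1\cdots X_m$ at its $n$th return to $H_\mu^o$, with $R_0=\id$. Thus $R_n=X_1\cdots X_n$ if $H_\mu$ is Zariski-connected.

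By a \emph{module} we mean a subquotient of the $H_\mu^o$-representation $V$, and by a \emph{factor} an irreducible module. Write $\|g\|_Z$ for the operator norm of $g$ on a module $Z$. For modules $Z$ and $Z'\neq 0$, put
\[
Z\preceq Z' \ \text{ if } \ \sup_n\frac{\|R_n\|_Z}{\|R_n\|_{Z'}}<\infty \ \text{ a.s.},\qquad
Z\prec Z' \ \text{ if } \ \lim_n\frac{\|R_n\|_Z}{\|R_n\|_{Z'}}=0 \ \text{ a.s.},
\]
and write $Z\asymp Z'$ if $Z\preceq Z'\preceq Z$. For a factor $Q$, let $E(Q)$ be the largest submodule of $V$ which is $\preceq Q$, and $N(Q)$ the largest one which is $\prec Q$. They exist because both properties are stable under sums.

We call $\mu$ \emph{critical} if $N(Q)=0$ for every factor $Q$. A \emph{minimal set} is a minimal non-empty closed $\Gamma_\mu$-invariant set, and $V_\nu$ denotes the linear span of $\supp\nu$.

\begin{theorem}[Critical case]\label{thm.critical}
Let $\mu$ be a critical probability measure on $\GL(V)$.
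\begin{enumerate}
\item The map $\nu\mapsto\supp\nu$ is a bijection from the ergodic stationary measures on $\PP(V)$ onto the minimal subsets of $\PP(V)$.
\item If $\F=\R$ or $\C$, then $V_\nu$ is a semisimple representation of $\Gamma_\mu$ for every stationary probability measure $\nu$ on $\PP(V)$.
\end{enumerate}
\end{theorem}

Part (2) contains \cite[Theorem 1.1]{AS2}; see Remark \ref{rk.compare}. As observed in \cite{AS2}, semisimplicity fails over non-archimedean fields. Part (1) is the form of rigidity that survives there.

We turn to an arbitrary $\mu$. To each factor $Q$ with $E(Q)\neq N(Q)$ attach the pair of $H_\mu$-invariant subspaces
\[
\Big(\sum_{h\in H_\mu}hE(Q),\ \sum_{h\in H_\mu}hN(Q)\Big),
\]
and let $(E_1,N_1),\ldots,(E_k,N_k)$ be the distinct pairs obtained. Given invariant subspaces $N\subset E$, a \emph{lift} of a measure on $\PP(E/N)$ is a stationary probability measure on $\PP(E)\setminus\PP(N)$ that projects to it.

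\begin{theorem}[General classification]\label{thm.main}
Let $\F$ be any local field and $\mu$ any probability measure on $\GL(V)$.
\begin{enumerate}
\item The sets $\Omega_i=\PP(E_i)\setminus\PP(N_i)$ are non-empty and pairwise disjoint. Every ergodic stationary measure on $\PP(V)$ is carried by one of them.
\item Every stationary probability measure on $\PP(E_i/N_i)$ has exactly one lift to $\Omega_i$.
\item Every minimal subset of $\PP(E_i/N_i)$ carries exactly one stationary probability measure, and these are all the ergodic measures on $\PP(E_i/N_i)$.
\end{enumerate}
Consequently
\[
\{\text{ergodic stationary measures on }\PP(V)\}\ \simeq\ \bigsqcup_{i=1}^k\,\{\text{minimal subsets of }\PP(E_i/N_i)\}.
\]
\end{theorem}

\begin{corollary}\label{cor.support}
An ergodic stationary measure on $\PP(V)$ is determined by its support. In particular, every minimal subset of $\PP(V)$ is uniquely ergodic.
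\end{corollary}

\begin{proof}
Two ergodic measures with the same support are carried by the same $\Omega_i$, and their projections have the same support. Apply (3) and then (2).
\end{proof}

Over the reals the answer is algebraic. The next theorem says that Theorem 1.3, Corollary 1.4 and Corollary 1.6(1) of \cite{AS2} remain true when their moment hypothesis is deleted. A stationary probability measure carried by a compact $H_\mu$-orbit is called \emph{homogeneous}.

\begin{theorem}[Real case]\label{thm.real}
Let $\F=\R$ and let $\mu$ be any probability measure on $\GL(V)$.
\begin{enumerate}
\item Each $H_\mu$-orbit in $\PP(V)$ carries at most one stationary probability measure.
\item There are invariant subspaces $V=F_1\supsetneq\cdots\supsetneq F_k\supsetneq F_{k+1}=0$ such that every homogeneous measure on $\PP(F_i/F_{i+1})$ has exactly one lift to $\PP(F_i)\setminus\PP(F_{i+1})$, and these lifts are precisely the ergodic stationary measures on $\PP(V)$. The latter are thus in bijection with
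\[
\bigsqcup_{i=1}^k\,\{\text{compact $H_\mu$-orbits in }\PP(F_i/F_{i+1})\}.
\]
\end{enumerate}
\end{theorem}

The criteria of \cite[Theorem 1.5 and Corollary 1.6(2)]{AS2} also have moment-free counterparts.

\begin{corollary}[Lifts and orbits]\label{cor.criteria}
Let $\F=\R$.
\begin{enumerate}
\item Suppose that $H_\mu$ is Zariski-connected. Let $W<V$ be invariant and $\overline\nu$ an ergodic stationary measure on $\PP(V/W)$. Then $\overline\nu$ has a lift to $\PP(V)\setminus\PP(W)$ if and only if $V_{\overline\nu}$ is the image of an invariant subspace $W'<V$ with $W'\preceq V_{\overline\nu}$ and $W'\cap W\prec V_{\overline\nu}$.
\item Let $\cO\subset\PP(V)$ be an $H_\mu^o$-orbit. Then $H_\mu\cO$ carries a stationary probability measure if and only if, for some factor $Q$, the orbit $\cO$ is a closed subset of $\PP(E(Q))\setminus\PP(N(Q))$ with compact image in $\PP(E(Q)/N(Q))$.
\end{enumerate}
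\end{corollary}

Like the Furstenberg--Kifer--Hennion spaces, the spaces $E(Q)$ are defined by almost sure growth. We do not give an integral test for them in the style of \cite{GM}. However, when the diagonal blocks are integrable, the effect of heavy tails in the other entries is easy to describe.

\begin{proposition}[Automatic integrability]\label{prop.moment}
Suppose that $\mu$ has finite first moment on each $H_\mu$-irreducible subquotient of $V$. Then every stationary probability measure on $\PP(V)$ is carried by the largest invariant subspace on which $\mu$ has finite first moment.
\end{proposition}

\subsection{Outline of the proof}
In \S\ref{sec.reduction} we pass to a Zariski-connected group by means of return times, as in \cite{AS2}.

In \S\ref{sec.nondeg} we study one ergodic measure $\nu$ through the limit points $\pi$ of the rescaled products $R_n$. We take from \cite[\S 3]{AS2} the idea of compressing the semigroup by such a limit to obtain a compact group $K$ acting on $\PP(\im\pi)$. There, a recurrence theorem for Birkhoff sums selects a suitable $\pi$, and this requires a first moment. We show instead that \emph{every} $\pi$ annihilates the radical of $V_\nu$ when $\F$ is archimedean. We also show, over any $\F$, that $\pi$ maps the support of $\nu$ into a single $K$-orbit. This gives uniqueness on minimal sets and on real orbits.

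In \S\ref{sec.growth} we prove that a module $Z\preceq Q$ satisfies either $Z\asymp Q$ or $Z\prec Q$, and that its composition factors decide which. This takes the place of Furstenberg--Kifer--Hennion theory. Lifts are then obtained from tightness and from fibrewise contraction, the mechanism behind uniqueness in \cite{AS1}. The remaining statements are deduced in \S\ref{sec.proofs}.

\section{Reduction to a Zariski-connected group}\label{sec.reduction}

Put $\Omega(Q)=\PP(E(Q))\setminus\PP(N(Q))$. In this section we derive Theorem \ref{thm.main} from the following statement, which is proved in \S\ref{sec.nondeg} and \S\ref{sec.growth}.

\begin{theorem}\label{thm.inter}
Suppose that $H_\mu$ is Zariski-connected, and let $Q$ be a factor.
\begin{enumerate}
\item A module $Z\preceq Q$ satisfies $Z\prec Q$ if and only if none of its composition factors is $\asymp Q$.
\item Every non-zero submodule of $E(Q)/N(Q)$ is $\asymp Q$.
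\item If $\nu$ is an ergodic stationary measure on $\PP(Z)$ for a module $Z$, then every non-zero quotient of $V_\nu$ is $\asymp V_\nu$. If $Z=V$ and $Q$ is a quotient of $V_\nu$, then $\nu(\Omega(Q))=1$.
\item Every stationary probability measure on $\PP(E(Q)/N(Q))$ has exactly one lift to $\Omega(Q)$.
\item The support of an ergodic stationary measure on $\PP(E(Q)/N(Q))$ carries no other stationary probability measure.
\end{enumerate}
\end{theorem}

We first fix notation. Stationary measures are always probability measures. We work on $B=\GL(V)^{\N}$ with the measure $\beta=\mu^{\otimes\N}$ and the shift $T$, and we write $M_n=b_1\cdots b_n$. The law of $M_n$ is denoted by $\mu^n$. The choice of norms does not affect $\preceq$ and $\prec$. We use sup norms in bases, so that every non-zero vector or endomorphism has a scalar multiple of norm one. If $Z$ is a subquotient of $Z'$, then $\|\cdot\|_Z\leq C\|\cdot\|_{Z'}$.

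We use the following standard facts freely (see \cite[Chapter 2]{BQbook}). A non-empty compact invariant set carries a stationary measure. Every stationary measure is an average of ergodic ones, and distinct ergodic measures are mutually singular. The support of a stationary measure is $\Gamma_\mu$-invariant. If $\nu$ is ergodic, then invariant Borel sets have measure $0$ or $1$, and Birkhoff's theorem gives $\overline{\Gamma_\mu x}=\supp\nu$ for $\nu$-almost every $x$.

The subgroup $H_\mu^o$ is open and normal in $H_\mu$, of finite index $r$. By Zariski density, the walk induced on $H_\mu/H_\mu^o$ is irreducible. Let $\tau$ be the least $n\geq1$ with $M_n\in H_\mu^o$, and let $\mu^o$ be the law of $M_\tau$. Then $(R_n)$ is the right random walk with step law $\mu^o$. Cutting words at their returns to $H_\mu^o$ shows that $\Gamma_{\mu^o}=\Gamma_\mu\cap H_\mu^o$. Hence $H_{\mu^o}=H_\mu^o$, and Theorem \ref{thm.inter} applies to $\mu^o$.

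\begin{lemma}\label{lemma.kappa}
There is a probability measure $\kappa$ on $\Gamma_\mu$ such that the following hold on any compact metrizable $H_\mu$-space.
\begin{enumerate}
\item If $\nu$ is $\mu$-stationary, then it is $\mu^o$-stationary and $\kappa\ast\nu=\nu$.
\item If $\nu$ is $\mu^o$-stationary, then $\kappa\ast\nu$ is $\mu$-stationary.
\item Every $\mu$-ergodic measure equals $\kappa\ast\nu_0$ for some $\mu^o$-ergodic measure $\nu_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a coset $c$ of $H_\mu^o$, let $\sigma_c$ be the least $n\geq0$ with $M_n\in c$. Let $\kappa$ be the average of the laws of the $r$ variables $M_{\sigma_c}$. Optional stopping for the bounded martingales $(M_n\nu)(f)$, with $f$ continuous, gives (1).

Call a word $b_1,\ldots,b_n$ \emph{fresh} if no non-empty suffix has its product in $H_\mu^o$. This holds exactly when $n=\sigma_c$ for some $c$. So $r\kappa$ is the sum over $n\geq 0$ of the laws of $M_n$ restricted to fresh words. Adding a letter on the left of a fresh word gives either a fresh word, or a word whose product lies in $H_\mu^o$ while that of no proper non-empty suffix does. For a word with product in $H_\mu^o$, the last condition is equivalent to the same condition on prefixes, that is, to its length being $\tau$. Every non-empty word of either kind arises once in this way. Therefore
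\[
\mu\ast(r\kappa)=r\kappa-\delta_{\id}+\mu^o,
\]
which gives (2). For (3), decompose $\nu$ into $\mu^o$-ergodic measures, convolve with $\kappa$, and use extremality.
\end{proof}

For a module $Z=U/U'$ and $g\in H_\mu$, put $gZ=gU/gU'$. An element $h\in H_\mu^o$ acts on $gZ$ as $g^{-1}hg$ acts on $Z$.

\begin{lemma}\label{lemma.conj}
Let $g\in H_\mu$. If $Z\preceq Z'$ then $gZ\preceq gZ'$, and if $Z\prec Z'$ then $gZ\prec gZ'$.
\end{lemma}

\begin{proof}
Assume $Z\neq0$ and put $f(h)=\|h\|_Z/\|h\|_{Z'}$ for $h\in H_\mu^o$. When $a,a'$ stay in a compact subset of $H_\mu^o$, the ratio $f(aha')/f(h)$ is bounded away from $0$ and $\infty$, uniformly in $h$. Consider the following upper limits as $n\to\infty$ along the indicated times:
\[
\ell_0=\limsup_{M_n\in H_\mu^o}f(M_n),\quad
\ell_1=\limsup_{M_n\in gH_\mu^o}f(g^{-1}M_n),\quad
\ell_2=\limsup_{M_n\in H_\mu^o}f(g^{-1}M_ng).
\]
We must show that if $\ell_0$ is almost surely finite (resp.\ zero), then so is $\ell_2$.

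Choose $p$ such that the event $\{M_p\in H_\mu^og^{-1}\}$ has positive probability. On this event, $M_{p+n}=a\,g^{-1}M_n(T^pb)$ with $a=M_pg\in H_\mu^o$, so $\ell_1(T^pb)\leq C(a)\ell_0(b)$. Since $T^pb$ is independent of $M_p$, the variable $\ell_1$ is almost surely finite (resp.\ zero).

Next choose $q\geq1$ and a compact set $L\subset H_\mu^o$ with $\mu^q(gL)>0$. Fix a rational $\epsilon>0$. Suppose that $M_n\in H_\mu^o$ and $f(g^{-1}M_ng)>\epsilon$ for infinitely many $n$. By L\'evy's conditional Borel--Cantelli lemma, applied in each residue class modulo $q$, almost surely infinitely many of these $n$ also satisfy $b_{n+1}\cdots b_{n+q}\in gL$. For such $n$ we have $M_{n+q}\in gH_\mu^o$ and $f(g^{-1}M_{n+q})\geq\epsilon/C(L)$. Hence $\ell_2\leq C(L)\ell_1$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}, assuming Theorem \ref{thm.inter}]
\textbullet\ (The subquotients.) A \emph{type} is an $\asymp$-class of factors. There are finitely many types, they are partially ordered by $\preceq$, and $E(Q)$, $N(Q)$ depend only on the type of $Q$. By Lemma \ref{lemma.conj}, the finite group $H_\mu/H_\mu^o$ acts on types preserving the order, with $gE(t)=E(gt)$ and $gN(t)=N(gt)$.

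If $t\preceq gt$, then $t\preceq gt\preceq\cdots\preceq g^rt=t$. So distinct types in one orbit are incomparable. It follows that the orbits are partially ordered by the rule: $\omega\leq\omega'$ if $t\preceq t'$ for some $t\in\omega$ and $t'\in\omega'$.

For an orbit $\omega$, put
\[
E_\omega=\sum_{t\in\omega}E(t),\qquad N_\omega=\sum_{t\in\omega}N(t),\qquad \Omega_\omega=\PP(E_\omega)\setminus\PP(N_\omega).
\]
Each composition factor of $N_\omega$ is $\prec$ some type in $\omega$, so its own type is not in $\omega$. Theorem \ref{thm.inter}(1) then gives $E(t)\cap N_\omega=N(t)$ for $t\in\omega$. In particular $\Omega(t)\subset\Omega_\omega$. We claim that the natural surjection
\begin{equation}\label{eq.sum}
\bigoplus_{t\in\omega}E(t)/N(t)\longrightarrow E_\omega/N_\omega
\end{equation}
is an isomorphism. By Theorem \ref{thm.inter}(2), an irreducible submodule of the left side which projects non-trivially to the summand $t$ has type $t$. It therefore lies in a single summand. Each summand injects, so the kernel contains no irreducible submodule, and the claim follows. The same argument shows:
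\begin{equation}\label{eq.socle}
\text{every irreducible submodule of $E_\omega/N_\omega$ has its type in $\omega$.}
\end{equation}

If $v\in E_\omega\setminus N_\omega$, then by \eqref{eq.socle} the orbit $\omega$ is the largest one represented among the composition factors of the module generated by $v$. Hence the sets $\Omega_\omega$ are pairwise disjoint. By \eqref{eq.sum}, the non-empty ones are $\Omega_1,\ldots,\Omega_k$.

\textbullet\ (Proof of (1).) By Theorem \ref{thm.inter}(3), every $\mu^o$-stationary measure on $\PP(V)$ is carried by $\bigcup_t\Omega(t)\subset\bigcup_i\Omega_i$. This applies to $\mu$-stationary measures, and each $\Omega_i$ is $H_\mu$-invariant.

\textbullet\ (Proof of (2).) By disjointness, a $\mu^o$-stationary measure on $\Omega_\omega$ is carried by $\bigcup_{t\in\omega}\Omega(t)$. Let $\eta$ be a $\mu^o$-ergodic measure on $\PP(E_\omega/N_\omega)$. If $V_\eta$ projects non-trivially to the summand $t$ in \eqref{eq.sum}, then $V_\eta\asymp t$ by Theorem \ref{thm.inter}(2) and (3). So $\eta$ is carried by a single $\PP(E(t)/N(t))$.

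Applying Theorem \ref{thm.inter}(4) to each summand, we see that every $\mu^o$-stationary measure $\overline\nu$ on $\PP(E_\omega/N_\omega)$ has exactly one $\mu^o$-stationary lift $\nu$. If $\overline\nu$ is $\mu$-stationary, then $\kappa\ast\nu$ is a $\mu$-stationary lift of $\kappa\ast\overline\nu=\overline\nu$. It is the only one, by Lemma \ref{lemma.kappa}(1).

\textbullet\ (Proof of (3).) Let $\overline\nu$ be $\mu$-ergodic on $X=\PP(E_\omega/N_\omega)$. Write $\overline\nu=\kappa\ast\nu_0$ with $\nu_0$ a $\mu^o$-ergodic measure, and put $Y_0=\supp\nu_0$. By the previous step and Theorem \ref{thm.inter}(5), $\nu_0$ is the only $\mu^o$-stationary measure on $Y_0$.

Let $\widetilde Y$ be the closure of $\{(gH_\mu^o,gy):g\in\Gamma_\mu,\ y\in Y_0\}$ in $H_\mu/H_\mu^o\times X$. Its fibre over the identity coset is $Y_0$. A $\mu$-stationary measure on $\widetilde Y$ gives this fibre mass $1/r$ and is $\mu^o$-stationary, so its restriction to the fibre is $\nu_0/r$. No two such measures are mutually singular, so there is only one.

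The projection $Y\subset X$ of $\widetilde Y$ is compact and carries $\overline\nu$. Every stationary measure on $Y$ is the image of one on $\widetilde Y$: take any measure above it and pass to a limit of Ces\`aro means. Hence $\overline\nu$ is the only stationary measure on $\supp\overline\nu$. This support is then minimal, since each of its non-empty closed invariant subsets carries a stationary measure. Conversely, every minimal set is the support of an ergodic measure.

Finally, the bijection in (2) is affine, so it preserves ergodicity.
\end{proof}

\section{The span of an ergodic stationary measure}\label{sec.nondeg}

In this section and the next, $H_\mu$ is Zariski-connected, so that $R_n=b_1\cdots b_n$. The \emph{radical} $\rad Z$ of a module $Z$ is the smallest submodule with semisimple quotient. This section is devoted to the following result.

\begin{theorem}\label{thm.key}
Let $Z$ be a module and $\nu$ an ergodic stationary measure on $\PP(Z)$ with $V_\nu=Z$. Let $Y$ be the Zariski closure of $\supp\nu$ in $\PP(Z)$ if $\F=\R$, and let $Y=\supp\nu$ otherwise.
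\begin{enumerate}
\item Every non-zero quotient of $Z$ is $\asymp Z$.
\item If $\nu'\neq\nu$ is an ergodic stationary measure on $Y$, then $V_{\nu'}\prec Z$.
\item If $\F=\R$ or $\C$, then $\rad Z\prec Z$.
\end{enumerate}
\end{theorem}

Part (1) is essentially contained in \cite[\S 4]{BB} and \cite[Lemma 3.3]{AS2}. Part (3) is a projective version of the result of Bougerol--Picard recalled in the introduction.

We will use the following \emph{zero-one law}. For non-zero modules $U,U'$, put $f_n=\|R_n\|_U/\|R_n\|_{U'}$. The ratio $f_{n+1}(b)/f_n(Tb)$ lies between two positive constants that depend only on $b_1$. So the events $\{f_n\to0\}$ and $\{\inf_nf_n>0\}$ are $T$-invariant, and have probability $0$ or $1$.

\subsection{Limit points of the random walk}
A measure on $\PP(Z)$ is \emph{non-degenerate} if every proper projective subspace is a null set. The two lemmas below are known (see \cite[Lemmas 2.3 and 3.5]{AS2}). We include the arguments because we need them over every local field. We keep the notation of Theorem \ref{thm.key}.

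\begin{lemma}\label{lemma.nondeg}
The measure $\nu$ is non-degenerate.
\end{lemma}

\begin{proof}
Consider the subspaces of least dimension among those of positive mass. Two of them meet in a null set, so the ones of largest mass form a non-empty finite set. By stationarity, $\mu$-almost every $g$ permutes this set, and hence so does $H_\mu$. By connectedness, each member $U$ is invariant. Ergodicity gives $\nu(\PP(U))=1$, so $U=Z$.
\end{proof}

Consequently $u\nu$ is defined for every non-zero $u\in\Endo(Z)$. It is a non-degenerate measure on $\PP(\im u)$, and it depends continuously on $u$ by dominated convergence.

Let $A\subset\Endo(Z)$ be the algebra spanned by the image of $\Gamma_\mu$. Let $\cC\subset A$ be the closure of the set of scalar multiples of this image; it is a semigroup containing the identity. For $b\in B$, let $\Lambda_b=\Lambda_b(Z)$ be the set of non-zero limits in $\Endo(Z)$ of sequences $\lambda_jR_{n_j}(b)$ with $\lambda_j\in\F$ and $n_j\to\infty$. Almost surely $\Lambda_b\subset\cC$.

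We need a theorem of Furstenberg and Guivarc'h--Raugi \cite{GR1}, which holds without moment assumptions (see \cite[II, Lemma 2.1]{BL} or \cite[Chapter 2]{BQbook}). For almost every $b$ there is a probability measure $\nu_b$ on $\PP(Z)$ such that
\begin{equation}\label{eq.martingale}
R_n(b)\,g\,\nu\longrightarrow\nu_b\qquad\text{for $\textstyle\sum_{j\geq0}2^{-j-1}\mu^j$-almost every $g$.}
\end{equation}
Moreover $\nu_b=b_1\nu_{Tb}$ and $\nu=\int\nu_b\,d\beta(b)$. Put $W_b=V_{\nu_b}$.

\begin{lemma}\label{lemma.limit}
For almost every $b$ the following hold.
\begin{enumerate}
\item If $\pi\in\Lambda_b$, $\gamma\in\cC$ and $\pi\gamma\neq0$, then $\pi\gamma\nu=\nu_b$ and $\im(\pi\gamma)=W_b$.
\item The submodule $AW_b$ generated by $W_b$ is $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq.martingale} and continuity of $u\mapsto u\nu$, we have $\pi g\nu=\nu_b$ for all $\pi\in\Lambda_b$ and all $g$ in a dense subset of $\Gamma_\mu$. A second use of continuity gives (1).

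Since $W_b=b_1W_{Tb}$, the map $b\mapsto AW_b$ is $T$-invariant, hence almost surely constant. Its value carries almost every $\nu_b$, and therefore carries $\nu$. This gives (2).
\end{proof}

\subsection{The compact group attached to a limit point}
The following is a variant of \cite[Proposition 3.7]{AS2}. What matters here is that it holds for every limit point.

\begin{proposition}\label{prop.compact}
Let $b$ be as in Lemma \ref{lemma.limit}, let $\pi\in\Lambda_b$, and put $W=W_b$. The set
\[
S=\{\pi\gamma|_W:\gamma\in\cC\}\setminus\{0\}
\]
is a non-empty subsemigroup of $\GL(W)$. The closure $K$ of its image in $\PGL(W)$ is a compact group which preserves $\nu_b$.
\end{proposition}

\begin{proof}
If $S$ were empty, we would have $\pi Z=\pi AW=0$. Let $s=\pi\gamma|_W\in S$. Since $\im\pi=W$, we have $\pi\gamma\pi\neq0$. Lemma \ref{lemma.limit}(1), applied to $\gamma\pi\in\cC$, gives $sW=W$ and $s\nu_b=\pi\gamma\pi\nu=\nu_b$. The identity $(\pi\gamma)(\pi\gamma')=\pi(\gamma\pi\gamma')$ now shows that $S$ is a semigroup.

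The measure $\nu_b=\pi\nu$ is non-degenerate on $\PP(W)$, so its stabilizer in $\PGL(W)$ is compact, by Furstenberg's argument: a limit $u$ of norm-one elements preserving $\nu_b$ satisfies $u\nu_b=\nu_b$, and is therefore onto. Finally, a non-empty closed subsemigroup of a compact group is a group.
\end{proof}

When $\F=\R$ or $\C$, we write $K_1$ for the compact group of those $s\in\GL(W)$ with $|\det s|=1$ whose class lies in $K$. We fix a $K_1$-invariant inner product on $W$, with norm $|\cdot|$. Then $S$ acts by similarities.

\subsection{Proof of Theorem \ref{thm.key}}
(1) Let $U\subsetneq Z$ be a submodule and let $b$ be as in Lemma \ref{lemma.limit}. If $\inf_n\|R_n\|_{Z/U}/\|R_n\|_Z=0$, then some $\pi\in\Lambda_b$ induces zero on $Z/U$. Then $W_b=\im\pi\subset U$, which contradicts $AW_b=Z$.

\smallskip
(2) Let $\nu'$ be an ergodic measure on $Y$ such that $U=V_{\nu'}$ is not $\prec Z$. We show that $\nu'_b=\nu_b$ almost surely, which implies $\nu'=\nu$. Almost every $b$ has the following three properties.
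\begin{itemize}
\item Lemma \ref{lemma.limit} holds for both $(Z,\nu)$ and $(U,\nu')$.
\item Some $\pi\in\Lambda_b(Z)$ has $\pi|_U\neq0$. This follows from the zero-one law. Note that $\pi|_U\in\Lambda_b(U)$.
\item Some $x_0=[w_0]\in\PP(W_b)$ has $\overline{\Gamma_\mu x_0}=\supp\nu$. Indeed $\nu$-almost every point has this orbit closure, and $\nu=\int\nu_b\,d\beta(b)$.
\end{itemize}
Fix such $b$, $\pi$ and $x_0$, and take $W,S,K$ from Proposition \ref{prop.compact}. Let $D\subset W$ be the union of the lines belonging to the compact orbit $Kx_0$. It is a closed cone.

If $\F=\R$, then $D$ is Zariski-closed. To see this, normalize $|w_0|=1$. The $K_1$-invariant polynomials separate the $K_1$-orbits, by the Stone--Weierstrass theorem and averaging. The non-zero homogeneous ones have even degree, because $-\id\in K_1$. So $D$ is defined by the polynomial equations $p(w)=p(w_0)|w|^{\deg p}$, where $p$ runs over the homogeneous invariants.

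For $g\in\Gamma_\mu$, the map $\pi g|_W$ is zero or belongs to $S$, so $\pi gw_0\in D$. Thus the cone $\pi^{-1}(D)$ contains $\Gamma_\mu w_0$. It is closed, and Zariski-closed if $\F=\R$, so it contains every line of $Y$. In other words,
\[
\pi\big(Y\setminus\PP(\ker\pi)\big)\subset Kx_0.
\]
Hence both $\nu_b=\pi\nu$ and $\nu'_b=\pi\nu'$ are carried by $Kx_0$.

We know that $\nu_b$ is $K$-invariant. Let $s=\pi\gamma|_W\in S$. As $s$ is invertible, $\pi\gamma\pi|_U=s\circ\pi|_U$ is non-zero. Lemma \ref{lemma.limit}(1) for $(U,\nu')$ gives $s\nu'_b=\pi\gamma\pi\nu'=\nu'_b$. So $\nu'_b$ is $K$-invariant too. An orbit of a compact group has only one invariant probability measure, whence $\nu'_b=\nu_b$.

\smallskip
(3) Let $J$ be the Jacobson radical of $A$. It is a nilpotent two-sided ideal, and $\rad Z=JZ$. Take $b$, $\pi$, $W$ and $S$ as in Proposition \ref{prop.compact}.

The algebra $A_\pi=\{\pi a|_W:a\in A\}$ is spanned by $S$. Since $S$ acts by similarities, $W$ is a semisimple $A_\pi$-module. Since $\pi\in A$, the set $\{\pi a|_W:a\in J\}$ is a nilpotent two-sided ideal of $A_\pi$. Such an ideal annihilates every semisimple module, so $\pi JW=0$. By Lemma \ref{lemma.limit}(2),
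\[
\pi(\rad Z)=\pi JAW=\pi JW=0.
\]
This holds for every $\pi\in\Lambda_b$, so $\|R_n\|_{\rad Z}/\|R_n\|_Z\to0$. \qed

\section{Comparison of growth and construction of lifts}\label{sec.growth}

We continue to assume that $H_\mu$ is Zariski-connected. A family of non-negative random variables $(\xi_\alpha)$ is \emph{tight} if $\sup_\alpha\mathbb{P}(\xi_\alpha>s)\to0$ as $s\to\infty$.

\subsection{A dichotomy for dominated modules}
For a factor $Q$ and a non-zero $u\in\Endo(Q)$, put
\[
c(u,b)=\inf_{n\geq0}\frac{\|uR_n(b)\|_Q}{\|u\|_Q\,\|R_n(b)\|_Q}.
\]
The next estimates are of a classical kind; compare \cite[Chapter III]{BL}.

\begin{lemma}\label{lemma.align}
Let $\eta$ be a non-degenerate probability measure on $\PP(Z)$ and let $Q$ be a factor. As $\delta\to0$,
\[
\sup_{u\neq0}\,\eta\{[v]:\|uv\|\leq\delta\|u\|\|v\|\}\to0
\qquad\text{and}\qquad
\sup_{u\neq0}\,\beta\{b:c(u,b)\leq\delta\}\to0,
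\]
where $u$ ranges over $\Endo(Z)$ and $\Endo(Q)$ respectively.
\end{lemma}

\begin{proof}
We may restrict $u$ to the unit sphere. Let $\phi(u)$ denote either of the random variables $\|uv\|/\|v\|$ and $c(u,b)$. It is $1$-Lipschitz in $u$.

For each fixed $u$ it is almost surely positive. In the first case this is non-degeneracy. In the second, take an ergodic measure $\nu$ on $\PP(Q)$. Then $V_\nu=Q$, so $\nu(\PP(\ker u))=0$, and almost surely $W_b\not\subset\ker u$. Lemma \ref{lemma.limit}(1) then gives $u\pi\neq0$ for all $\pi\in\Lambda_b(Q)$, so $c(u,b)>0$.

If $u_j\to u$ and $\delta_j\to0$, we get
\[
\mathbb{P}(\phi(u_j)\leq\delta_j)\leq\mathbb{P}\big(\phi(u)\leq\delta_j+\|u-u_j\|\big)\to0.
\]
Compactness of the unit sphere finishes the proof.
\end{proof}

\begin{proposition}\label{prop.dichotomy}
Let $Q$ be a factor and $Z\preceq Q$ a module.
\begin{enumerate}
\item Either $Z\prec Q$ or $Z\asymp Q$.
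\item If $Z$ has a submodule $U$ with $U\prec Q$ and $Z/U\prec Q$, then $Z\prec Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $Z\neq0$. Put $f_n=\|R_n\|_Z/\|R_n\|_Q$, $f^*=\sup_nf_n$ and $\ell=\limsup_nf_n$. Let $\sigma$ be an almost surely finite stopping time. Then $b'=T^\sigma b$ has law $\beta$ and is independent of $R_\sigma$. Writing $R'_n=R_n(b')$, we have $R_{\sigma+n}=R_\sigma R'_n$ and
\begin{equation}\label{eq.lower}
\|R_{\sigma+n}\|_Q\geq c(R_\sigma,b')\,\|R_\sigma\|_Q\,\|R'_n\|_Q.
\end{equation}
Put $\xi_\sigma=f^*(b')/c(R_\sigma,b')$. By Lemma \ref{lemma.align} and the finiteness of $f^*$, the family $(\xi_\sigma)$ indexed by all such stopping times is tight.

(1) If $Z\not\asymp Q$, then $\inf_nf_n=0$ almost surely, by the zero-one law. Given $\epsilon>0$, let $\sigma$ be the first time at which $f_n\leq\epsilon$. Submultiplicativity on $Z$ and \eqref{eq.lower} give $\ell\leq\epsilon\,\xi_\sigma$. Letting $\epsilon\to0$ and using tightness, we obtain $\ell=0$ almost surely.

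(2) Multiplication of block triangular matrices gives a constant $C$ such that
\[
\|gg'\|_Z\leq C\big(\|g\|_U\|g'\|_Z+\|g\|_Z\|g'\|_{Z/U}\big)\qquad(g,g'\in H_\mu).
\]
Take a constant time $\sigma=m$, and $g=R_m$, $g'=R'_n$. Divide by \eqref{eq.lower} and let $n\to\infty$. The second term disappears because $Z/U\prec Q$, leaving
\[
\ell\leq C\,\frac{\|R_m\|_U}{\|R_m\|_Q}\,\xi_m.
\]
Since $U\prec Q$, the right side tends to zero in probability as $m\to\infty$.
\end{proof}

\subsection{Existence and uniqueness of lifts}
The following replaces the contracting case \cite[Theorem 1.1]{AS1}.

\begin{proposition}\label{prop.lift}
Let $Q$ be a factor and let $N\subset E$ be submodules of $V$ with $E\preceq Q$ and $N\prec Q$. Let $\overline\nu$ be a stationary measure on $\PP(E/N)$ such that $V_\eta\asymp Q$ for almost every ergodic component $\eta$. Then $\overline\nu$ has exactly one lift $\nu$ to $\Omega=\PP(E)\setminus\PP(N)$. Moreover, $\mu^n\ast m\to\nu$ weakly on $\PP(E)$ for every probability measure $m$ on $\Omega$ that projects to $\overline\nu$.
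\end{proposition}

\begin{proof}
Let $\overline v$ be a random unit vector of $E/N$, independent of $b$, such that $[\overline v]$ has law $\overline\nu$. We claim that the variables
\[
\zeta_n=\|R_n\|_Q/\|R_n\overline v\|
\]
form a tight family. If $\overline\nu=\eta$ is ergodic, then $\zeta_n$ is the product of $\|R_n\|_Q/\|R_n\|_{V_\eta}$ and $\|R_n\|_{V_\eta}/\|R_n\overline v\|$. The first sequence is almost surely bounded. The second is tight by Lemmas \ref{lemma.nondeg} and \ref{lemma.align}. In general, $\sup_n\mathbb{P}(\zeta_n>s)$ is at most the average of the same quantity over the ergodic components, and the claim follows by dominated convergence.

Let $m$ be as in the statement; a linear section of $E\to E/N$ provides one. Choose a random vector $v\in E$ above $\overline v$, independent of $b$, such that $[v]$ has law $m$. Then
\[
\frac{\|R_nv\|}{\|R_n\overline v\|}\leq\|v\|\,\frac{\|R_n\|_E}{\|R_n\|_Q}\,\zeta_n,
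\]
and the right side is tight. The function $[w]\mapsto\|w\|/\|\overline w\|$ is proper on $\Omega$, so the measures $\mu^n\ast m$ are tight on $\Omega$. They all project to $\overline\nu$. Any limit point of their Ces\`aro means is therefore a lift.

Now let $\nu$ be any lift. Disintegrating $m$ and $\nu$ over $\overline\nu$, we can choose a pair $(v,v')$ of vectors above $\overline v$, independent of $b$, such that $[v]$ has law $m$ and $[v']$ has law $\nu$. Since $v-v'\in N$,
\[
\frac{\|R_nv-R_nv'\|}{\|R_nv\|}\leq C\,\|v-v'\|\,\frac{\|R_n\|_N}{\|R_n\|_Q}\,\zeta_n,
\]
which tends to zero in probability. So does the distance between $R_n[v]$ and $R_n[v']$ in $\PP(E)$. These points have laws $\mu^n\ast m$ and $\nu$. Hence $\mu^n\ast m\to\nu$, which also proves uniqueness.
\end{proof}

\subsection{Proof of Theorem \ref{thm.inter}}
(1) If $Z\prec Q$, then every composition factor of $Z$ is $\prec Q$. Conversely, if none is $\asymp Q$, then all are $\prec Q$ by Proposition \ref{prop.dichotomy}(1). Induction on the length, using Proposition \ref{prop.dichotomy}(2), gives $Z\prec Q$.

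(2) Let $U$ be a submodule with $N(Q)\subsetneq U\subset E(Q)$. It is not $\prec Q$, so by (1) it has a composition factor $\asymp Q$. This factor does not occur in $N(Q)$, so it occurs in $U/N(Q)$. Hence $Q\preceq U/N(Q)\preceq Q$.

(3) The first assertion is Theorem \ref{thm.key}(1). If $V_\nu\subset V$ and $V_\nu\asymp Q$, then $V_\nu\subset E(Q)$ and $V_\nu\not\subset N(Q)$. Lemma \ref{lemma.nondeg} gives $\nu(\PP(N(Q)))=0$.

(4) By (2), Proposition \ref{prop.lift} applies.

(5) Let $\nu$ be an ergodic measure on $\PP(E(Q)/N(Q))$ and $\nu'$ an ergodic measure on its support. By (2), $V_{\nu'}\asymp Q\asymp V_\nu$. Theorem \ref{thm.key}(2) forces $\nu'=\nu$. \qed

\section{Proofs of the remaining statements}\label{sec.proofs}

Theorem \ref{thm.main} is now established, and $H_\mu$ is again arbitrary. The results of \S\ref{sec.nondeg} and \S\ref{sec.growth} will be applied to $\mu^o$.

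\subsection{Proof of Theorem \ref{thm.critical}}
All the spaces $N_i$ vanish. By Theorem \ref{thm.main}(1) and (3), the support of an ergodic measure is minimal and uniquely ergodic. Every minimal set is such a support, so (1) holds.

For (2), let $\eta$ be a $\mu^o$-ergodic measure on $\PP(V)$ and $Q$ an irreducible quotient of $V_\eta$. Theorem \ref{thm.key} gives $\rad V_\eta\prec V_\eta\asymp Q$. Hence $\rad V_\eta\subset N(Q)=0$, and $V_\eta$ is semisimple. A $\mu$-stationary measure $\nu$ is an average of such measures $\eta$, so $V_\nu$ is semisimple under $H_\mu^o$. Averaging equivariant projections over $H_\mu/H_\mu^o$ shows that it is semisimple under $H_\mu$, and hence under $\Gamma_\mu$. \qed

\begin{remark}[Finite first moment]\label{rk.compare}
Assume the hypotheses of \cite[Theorem 1.1]{AS2}: $\F=\R$, $\mu$ has finite first moment, and all non-zero invariant subspaces have the same top Lyapunov exponent. These properties pass to $\mu^o$ by \cite[\S 2]{AS2}. If $N(Q)\neq0$, take an irreducible submodule $U\subset N(Q)$. Its top exponent is maximal and $U\prec Q$, so $U$ and $Q$ have the same top exponent. For two strongly irreducible representations with finite first moments and equal top exponents, \cite[Lemma 3.6]{AS2} states that $\|R_n\|_U/\|R_n\|_Q$ is almost surely bounded below along a subsequence. This contradicts $U\prec Q$. Thus $\mu$ is critical in our sense.
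\end{remark}

\subsection{Proof of Theorem \ref{thm.real}}
Orbits of real algebraic actions are locally closed, so the orbit space is countably separated \cite[Theorems 3.1.3 and 2.1.14]{Z}. An ergodic measure is therefore carried by a single orbit. If $\nu$ is $\mu^o$-ergodic and carried by the $H_\mu^o$-orbit $\cO$, then $V_\nu$ is the span of $\cO$. The Zariski closure of $\supp\nu$ is $H_\mu^o$-invariant and meets $\cO$, so it contains $\overline\cO$.

\smallskip
(i) \emph{Uniqueness on orbits.} Two $\mu^o$-ergodic measures on $\cO$ have the same span, so they coincide by Theorem \ref{thm.key}(2). An $H_\mu$-orbit is a finite union of $H_\mu^o$-orbits, which $\Gamma_\mu$ permutes transitively. A $\mu$-stationary measure on it gives them equal mass, and its normalized restrictions are $\mu^o$-stationary. This proves (1). The argument applies equally in every $H_\mu$-invariant subquotient of $V$. In particular, homogeneous measures are ergodic.

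\smallskip
(ii) \emph{Ergodic measures on $\PP(E_i/N_i)$ are homogeneous.} As in \S\ref{sec.reduction}, such a measure equals $\kappa\ast\nu_0$, where $\nu_0$ is $\mu^o$-ergodic on some $\PP(E(Q)/N(Q))$. Let $\cO$ be the $H_\mu^o$-orbit carrying $\nu_0$. If the compact invariant set $\overline\cO\setminus\cO$ were non-empty, it would carry a $\mu^o$-ergodic measure $\nu'\neq\nu_0$. Theorem \ref{thm.key}(2) would give $V_{\nu'}\prec V_{\nu_0}$, contrary to Theorem \ref{thm.inter}(2). So $\cO$ is compact, and so is the orbit $H_\mu\cO$ which carries $\kappa\ast\nu_0$.

\smallskip
(iii) \emph{The filtration.} Let $\omega_i$ be the orbit of types that defines $(E_i,N_i)$. Renumber so that $\omega_i\leq\omega_j$ implies $j\leq i$, and put $G_i=N_i+E_{i+1}+\cdots+E_k$. No composition factor of $G_i$ has its type in $\omega_i$, so $G_i\cap E_i=N_i$ by \eqref{eq.socle}.

Put $F_1=V$. Given $F_i\supset E_i+\cdots+E_k$, choose an $H_\mu$-invariant subspace $F_{i+1}$ which is maximal subject to
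\[
G_i\subset F_{i+1}\subset F_i,\qquad F_{i+1}\cap E_i=N_i.
\]
Then $\Omega_i\subset\PP(F_i)\setminus\PP(F_{i+1})$. By Theorem \ref{thm.main}(1), every stationary measure on $\PP(F_i)\setminus\PP(F_{i+1})$ is carried by $\Omega_i$. For the same reason $\PP(F_{k+1})$ carries no stationary measure, so $F_{k+1}=0$.

The space $E_i/N_i$ embeds in $F_i/F_{i+1}$. By maximality of $F_{i+1}$, it meets every non-zero invariant subspace of $F_i/F_{i+1}$. It therefore contains every semisimple one.

\smallskip
(iv) \emph{Conclusion.} In view of (i), (ii), (iii) and Theorem \ref{thm.main}, it remains to check that a compact $H_\mu$-orbit in $\PP(F_i/F_{i+1})$ lies in $\PP(E_i/N_i)$. The unipotent radical of $H_\mu$ fixes a point of this orbit. Indeed, trajectories of a one-parameter unipotent group in projective space converge to fixed points, and one argues by induction along a central series. Being normal and unipotent, the unipotent radical then acts trivially on the span of the orbit. This span is thus a representation of a reductive group, so it is semisimple, and (iii) applies. \qed

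\subsection{Proof of Corollary \ref{cor.criteria}}
(1) Suppose that $W'$ exists. Let $Q$ be an irreducible quotient of $V_{\overline\nu}$, so that $Q\asymp V_{\overline\nu}$. Proposition \ref{prop.lift}, with $E=W'$ and $N=W'\cap W$, gives a lift.

Conversely, if there is a lift, then almost every ergodic component $\nu$ of it is a lift. The space $V_\nu$ maps onto $V_{\overline\nu}$, so $\rad V_\nu\prec V_\nu\asymp V_{\overline\nu}$ by Theorem \ref{thm.key}. In the semisimple module $V_\nu/\rad V_\nu$, choose an invariant complement to the image of $W\cap V_\nu$. Its preimage $W'\subset V_\nu$ maps onto $V_{\overline\nu}$ and satisfies $W'\cap W\subset\rad V_\nu$.

(2) By Lemma \ref{lemma.kappa} and step (i) above, $H_\mu\cO$ carries a $\mu$-stationary measure if and only if $\cO$ carries a $\mu^o$-stationary one. We may thus assume that $H_\mu$ is Zariski-connected. Let $\psi$ be the projection of $\Omega(Q)$ to $\PP(E(Q)/N(Q))$.

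We start with an observation. Let $\cO'\subset\Omega(Q)$ be an orbit and $\overline\nu$ a stationary measure on $\psi(\cO')$. A Borel section gives a measure $m$ on $\cO'$ above $\overline\nu$. By the convergence in Proposition \ref{prop.lift}, the lift of $\overline\nu$ is carried by $\overline{\cO'}\cap\Omega(Q)$.

Taking $\cO'=\cO$ shows that the condition is sufficient. Conversely, let $\nu$ be an ergodic measure on $\cO$. Then $\cO\subset\Omega(Q)$ for some $Q$, and $\psi(\cO)$ is compact by step (ii). Suppose that $(\overline\cO\setminus\cO)\cap\Omega(Q)$ contains an orbit $\cO'$. Since $\psi(\cO)$ is closed, $\psi(\cO')=\psi(\cO)$. By the observation, $\nu$ is carried by $\overline{\cO'}\subset\overline\cO\setminus\cO$, a contradiction. \qed

\subsection{Proof of Proposition \ref{prop.moment}}
By Theorem \ref{thm.main}(1), it is enough to show that the subadditive function $\ell(g)=\log\max\{\|g\|_{E_i},\|g^{-1}\|_{E_i}\}$ is $\mu$-integrable for each $i$.

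By Wald's identity, $\mu^o$ has finite first moment on every factor. By the law of large numbers, almost surely $\log^+\|R_n\|_Q$ and $\log|\det R_n|_Q|$ are $O(n)$ for all factors $Q$. The definition of $E_i$ then gives $\log^+\|R_n\|_{E_i}=O(n)$, and Cramer's rule gives $\ell(R_n)=O(n)$. So the i.i.d.\ variables $\ell(R_{n-1}^{-1}R_n)$ are almost surely $O(n)$. By the Borel--Cantelli lemma, $\int\ell\,d\mu^o<\infty$.

Let $c$ be a coset of $H_\mu^o$ with $\mu(c)>0$. Conditionally on $b_1\in c$, the variables $b_1$ and $b_2\cdots b_\tau$ are independent. By Fubini's theorem, $\int_c\ell(gh)\,d\mu(g)<\infty$ for some $h$. Since $\ell(g)\leq\ell(gh)+\ell(h)$, summing over $c$ completes the proof. \qed

\begin{remark}[Two examples in dimension two]\label{rk.examples}
Let $\mu$ be the law of the real affine map $x\mapsto x/2+\xi$, acting linearly on $V=\R^2$, and let $Q$ be the trivial quotient. Then $N(Q)$ is the line of translations. We have $E(Q)=V$ exactly when the partial sums of $\sum2^{-n}\xi_n$ are almost surely bounded, that is, when $\mathbb{E}\log^+|\xi|<\infty$. So the pairs $(E_i,N_i)$ are not determined by the diagonal blocks.

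Over $\mathbb{Q}_p$, the Dirac mass at $x\mapsto x+1$ is critical. Its minimal sets are the point at infinity and the cosets of $\mathbb{Z}_p$. Thus Theorems \ref{thm.critical}(2) and \ref{thm.real}(1) do not extend to $\mathbb{Q}_p$.
\end{remark}

\begin{remark}[Affine Grassmannians]
Let $\mu$ be any symmetric Zariski-dense probability measure on $\GL_d(\R)\ltimes\R^d$ or $\SL_d(\R)\ltimes\R^d$, and let $0\leq 2j<d$. Then there is no stationary probability measure on the space of affine $j$-planes of $\R^d$. For compactly supported $\mu$ this is due to Benoist--Bru\`ere \cite{BB}.

To prove it, embed that space as they do in $\PP(V)\setminus\PP(W)$, where $V=\wedge^{j+1}\R^{d+1}$ and $W=\wedge^{j+1}\R^d$. Both $W$ and $V/W\simeq\wedge^j\R^d$ are irreducible, and $W$ has no invariant complement. For Euclidean norms, $\|g\|_W/\|g\|_{V/W}$ is the singular value $s_{j+1}(g)$ of the linear part of $g$. We have
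\[
s_{j+1}(g)\,s_{j+1}(g^{-1})=s_{j+1}(g)/s_{d-j}(g)\geq1.
\]
As $R_n$ and $R_n^{-1}$ have the same law, $\beta(s_{j+1}(R_n)\geq1)\geq1/2$ for all $n$. Hence $W\not\prec V/W$, and $\mu$ is critical. By Theorem \ref{thm.critical}(2), every stationary measure on $\PP(V)$ is carried by $\PP(W)$.
\end{remark}

\end{document}
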